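\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\newcommand{\dpr}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbf R}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\cb}{\mathcal B}
\newcommand{\cg}{\mathcal G}
\newcommand{\ck}{\mathcal K}
\newcommand{\cm}{\mathcal M}
\newcommand{\ct}{\mathcal T}
\newcommand{\cv}{\mathcal V}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Soliton resolution for generic beam equations]
{Soliton resolution and asymptotic stability for traveling waves of generic beam equations}
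\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the beam equation $u_{tt}+u_{xxxx}+u+N_V(u)=0$ on the line, where $N_V$ is the variational derivative of $\int V(u,u_x)\,dx$. For a Baire generic potential $V$, we prove that every solution which is bounded in the energy space decomposes, outside a set of times of density zero, into widely separated traveling waves and a linear wave of small amplitude. No smallness, symmetry or decay is required of the data. The result holds among the $C^k$ potentials whose $k$-jet at the origin vanishes, for each $2\le k\le\infty$.

For generic smooth potentials vanishing near the origin, we also prove that the waves which strictly satisfy the linear stability criterion of Stanislavova and Stefanov are asymptotically stable in the local energy norm. Here there are no exceptional times, and nothing is assumed about internal modes, resonances or the Fermi golden rule.

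Both results rest on a Liouville theorem for non-radiating solutions. If the plane curve $x\mapsto(u,u_x)$ changes with time, then at some instant it touches a small circle. A smoothed step of $V$ across this circle produces high frequency radiation, which the rest of the solution cannot cancel.
\end{abstract}

\maketitle

\section{Introduction and motivation}

This paper concerns the long time behavior of second order in time PDE's $u_{tt}+\mathcal Lu+N(u)=0$. We work with the beam equation
\begin{equation}\label{beam}
u_{tt}+u_{xxxx}+u+N_V(u)=0,\qquad (t,x)\in\R\times\R,
\end{equation}
for a real function $u$, where
$$
N_V(u)=\p_1V(u,u_x)-\p_x[\p_2V(u,u_x)].
$$
The potential $V\in C^2(\R^2)$ vanishes at the origin, together with its first and second derivatives. We write $Ju=(u,u_x)$ and $J^*(G_1,G_2)=G_1-\p_xG_2$, so that $N_V(u)=J^*\nabla V(Ju)$. The energy space is $X=H^2\times L^2$. For $\vec u=(u,u_t)$, its norm and the conserved energy and momentum are
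$$
\|\vec u\|_X^2=\int u_{xx}^2+u^2+u_t^2,\qquad
E=\frac12\|\vec u\|_X^2+\int V(Ju),\qquad P=-\int u_tu_x .
$$
The same norm taken over a set $I$ is denoted by $\|\cdot\|_{X(I)}$.

A traveling wave is a solution $\vp(x-ct)$ with $\vp\in H^2$. Its data are $\vec\vp=(\vp,-c\vp')$, and its stability is governed by the operator
$$
H=\p_x^4+c^2\p_x^2+1+J^*\nabla^2V(J\vp)J .
$$
Suppose that $H$ has exactly one negative eigenvalue, which is simple, and that its kernel is spanned by $\vp'$. Under a further non-degeneracy condition, Stanislavova and Stefanov \cite{SS} showed that the wave is linearly stable exactly when
\begin{equation}\label{index}
|c|\ge\omega^*(H):=\frac{\|\vp'\|_{L^2}}{2\sqrt{-\dpr{H^{-1}\vp''}{\vp''}}},
\end{equation}
with $\omega^*(H)=\infty$ if the quantity under the root is not positive. They expressed the hope that this would lead to an asymptotic stability analysis for most models of the form above.

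For beam equations, orbital stability was studied by Levandosky \cite{Lev} and by Benci and Fortunato \cite{BF}, and the spectral theory was recently taken further in \cite{IPS}. Scattering is known for defocusing nonlinearities in high dimensions \cite{Pau}. We know of no asymptotic stability result for the traveling waves. Behind this problem stands a larger one, the soliton resolution conjecture. We are thus led to the following.

\medskip
\noindent{\bf Question:} Is it true, for most potentials $V$, that the stable waves of \eqref{beam} are asymptotically stable, and that every bounded solution breaks up into traveling waves and radiation?
\medskip

One approach to such questions is complete integrability, from the work of Eckhaus and Schuur on KdV \cite{ES} to the recent resolution theorem for the Benjamin--Ono equation \cite{GGM}. A second one uses the light cone structure and the scaling of energy critical wave equations. It gives resolution along a sequence of times without symmetry \cite{DJKM}, and for all times in symmetric settings, see \cite{JL}. Neither applies to \eqref{beam}.

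A third approach is perturbative. Near a single wave, one uses virial identities or dispersive estimates, and one needs information on the internal modes, on the threshold resonances, and on the coupling to the continuous spectrum (the Fermi golden rule). See \cite{SW,KMM}, and \cite{CLY} for a recent result on moving kinks.

Finally, there are soft results for large data. Tao \cite{Tao} constructed a compact attractor for high dimensional Schr\"odinger equations. Soffer and his collaborators split general solutions into a free wave and a weakly localized part, see \cite{Sof}. Chatterjee \cite{Cha} proved a statistical form of the conjecture through lattice approximations. The difficulty, for an individual solution, is to show that the localized part consists of traveling waves, rather than of breathers or more complicated recurrent motions. Komech conjectured that this is so for generic equations. This has been confirmed for models such as a field coupled to a particle, see the survey \cite{KK}. It is also supported by the non-persistence results for periodic and quasiperiodic solutions in \cite{Sig,Den,GGSZ}.

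{\it We give a positive answer to the Question for \eqref{beam}, with ``most'' understood in the sense of Baire category, and with resolution holding outside a set of times of density zero.} We are not aware of an earlier resolution theorem, even along a sequence of times, for large solutions of a local, conservative, non-integrable equation with a family of stable traveling waves.

\subsection{Examples}\label{sec:ex}

\subsubsection{The power beam equation}
The model of \cite{Lev,SS} has $V(z)=-|z_1|^{p+1}/(p+1)$. It belongs to the spaces $\cv^k$ defined below whenever $2\le k<p+1$. Our resolution theorem applies to its generic small $C^k$ perturbations.

\subsubsection{A softening foundation}
In the suspension bridge model of McKenna and Walter \cite{MW}, the restoring force is exactly linear for small displacements and weaker for large ones. A smooth potential with these features is $V_*(z)=-\frac\theta2z_1^2\beta(z_1)$. Here $0<\theta<1$, $0\le\beta\le1$, $\beta=0$ on $[-1,1]$ and $\beta=1$ outside $[-2,2]$. If $\|V-V_*\|_{C^2(\R^2)}$ is small, then $E$ is comparable to $\|\vec u\|_X^2$, so all solutions are bounded.

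Many of them do not disperse. Take $u=a\chi(x/l)\cos kx$ and $u_t=-\sqrt2k\,u_x$, where $\chi$ is a bump function and $k^4=1-\theta$. As $a,l\to\infty$, the ratio $E/P$ for $V_*$ tends to $\sqrt2k<\sqrt2$. On the other hand, $|P|\le\|\vec u\|_X^2/(2\sqrt2)$, so $E\ge(\sqrt2-o(1))|P|$ as $\|Ju\|_{L^\infty}\to0$. Hence, for an open set of potentials and of data, the amplitude stays bounded below, and the decomposition in Corollary \ref{cor:1} contains at least one wave.

\subsection{Some general features of the equation}
Let $D=-i\p_x$, $\Om(\xi)=\sqrt{1+\xi^4}$, $\Om=\Om(D)$ and $S(t)=e^{-it\Om}$. We put $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, and norms without a subscript are $L^2$ norms. Throughout, we identify $\vec u$ with
$$
\psi=\Om u+iu_t,\qquad\text{so that}\qquad u=\Om^{-1}\Re\psi,\quad\|\psi\|=\|\vec u\|_X,\quad P=\tfrac12\dpr{D\Om^{-1}\psi}{\psi}.
$$
Equation \eqref{beam} becomes $i\psi_t=\Om\psi+N_V(u)$. By a solution we mean a continuous $L^2$ valued function satisfying
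\begin{equation}\label{duh}
\psi(t)=S(t-s)\psi(s)-i\int_s^tS(t-\si)N_V(u(\si))\,d\si .
\end{equation}
We have $\|Ju\|_{L^\infty}\le C\|\psi\|$ and, pointwise,
\begin{equation}\label{Nbd}
|N_V(u)|\le C\varpi(|Ju|)(|u|+|u_x|+|u_{xx}|),\qquad\varpi(r):=\sup_{|z|\le r}|\nabla^2V(z)|.
\end{equation}
For every $f\in L^2$,
\begin{equation}\label{pair}
\frac d{dt}\dpr{\psi(t)}{S(t)f}=-i\dpr{N_V(u(t))}{S(t)f}.
\end{equation}
If $u,\tilde u$ are solutions for the potentials $V,\tilde V$ with the same data at time $s$, then
\begin{equation}\label{diff}
Ju(t)-J\tilde u(t)=-\int_s^tJ\frac{\sin((t-\si)\Om)}{\Om}J^*\big[\nabla V(Ju)-\nabla\tilde V(J\tilde u)\big](\si)\,d\si .
\end{equation}
Since $J\Om^{-1}J^*$ is bounded on $L^2$, Gronwall's inequality gives uniqueness for the Cauchy problem. For smooth $V$, the map $N_V:H^2\to L^2$ is smooth and Lipschitz on bounded sets, so the problem is locally well posed in $X$.

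\section{Main Results}

We use two kinds of spaces of potentials. For $2\le k\le\infty$ and $\rho>0$, let
\begin{align*}
\cv^k&=\{V\in C^k(\R^2):\ \p^\alpha V(0)=0\ \text{for all}\ |\alpha|\le k\},\\
\cv_\rho&=\{V\in C^\infty(\R^2):\ V(z)=0\ \text{for}\ |z|\le\rho\}.
\end{align*}
They are complete for the metric $\sum_{j\le k}2^{-j}\min(1,\|V-W\|_{C^j(\R^2)})$, with $k=\infty$ in the case of $\cv_\rho$.

\subsection{Soliton resolution}

\begin{definition}\label{def:res}
A solution $u$ is \emph{$\ve$-resolved} at time $t_0$ if there are nonzero traveling waves $u_1,\dots,u_l$ of \eqref{beam}, $l\ge0$, intervals $I_1,\dots,I_l$ at mutual distances at least $1/\ve$, and a solution $v$ of $v_{tt}+v_{xxxx}+v=0$, such that $\sum_j\|\vec u_j\|_X^2\le\|\vec u(t_0)\|_X^2+\ve$ and, for all $|t-t_0|\le1/\ve$,
$$
\Big\|\vec u(t)-\sum_{j=1}^l\vec u_j(t)-\vec v(t)\Big\|_X+\|Jv(t)\|_{L^\infty}+\sum_{j=1}^l\|\vec u_j(t)\|_{X(\R\setminus I_j)}\le\ve .
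$$
\end{definition}

Our principal result is the following.

\begin{theorem}\label{th:res}
For each $2\le k\le\infty$ there is a dense $G_\de$ set $\cg^k\subset\cv^k$ with the following property. Given $V\in\cg^k$, $B>0$ and $\ve>0$, there is $T_0$ such that every solution of \eqref{beam} on an interval $[0,T]$, with $T\ge T_0$ and $\sup_t\|\vec u(t)\|_X\le B$, is $\ve$-resolved at all times in $[0,T]$ outside a set of measure at most $\ve T$.
\end{theorem}

\begin{corollary}\label{cor:1}
Let $V\in\cg^k$, and let $u$ be a solution on $[0,\infty)$ which is bounded in $X$. Then there are a set $\mathcal D\subset[0,\infty)$ of density one and a function $\ve(t)\to0$ such that $u$ is $\ve(t)$-resolved at every $t\in\mathcal D$.

Moreover, \eqref{beam} has no breathers, standing or moving: a solution with $u(t+T,x)\equiv u(t,x-a)$ for some $T>0$ and $a\in\R$ is a traveling wave.
\end{corollary}

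\noindent{\bf Remarks:}
\begin{itemize}
\item Only the equation is generic. For each $V\in\cg^k$ the theorem covers all bounded solutions, and $T_0$ is uniform on balls of $X$. We need no uniqueness, non-degeneracy or stability of the waves.
\item We do not remove the exceptional times, and the waves $u_j$ and $v$ may depend on $t_0$.
\item The proof perturbs $V$ in both of its variables. It does not decide the question for a given potential, nor for generic potentials depending on $u$ alone.
\end{itemize}

\subsection{A Liouville theorem}

\begin{definition}
A solution on $\R$ which is bounded in $X$ is \emph{non-radiating} if, for some $K$,
\begin{equation}\label{NR}
\lim_{t\to\pm\infty}\dpr{\psi(t)}{S(t)f}=0\qquad\text{whenever}\quad\hat f\in C_c^\infty(\{|\xi|>K\}).
\end{equation}
\end{definition}

This property is invariant under space-time translations. It asks for no compactness or decay, and it says nothing about low frequencies.

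\begin{theorem}\label{th:liou}
For each $\rho>0$ there is a dense $G_\de$ set $\cg_\rho\subset\cv_\rho$ such that, for $V\in\cg_\rho$, every non-radiating solution with $\sup_{t,x}|Ju|>\rho$ is a traveling wave.
\end{theorem}

The solutions with $\sup|Ju|\le\rho$ are linear waves. We shall see that $\cg_\rho\subset\cg^k$ for all $\rho$ and $k$.

\subsection{Application to asymptotic stability}

\begin{theorem}\label{th:as}
Let $V\in\cg_\rho$ and let $\vp(x-c_0t)$ be a nonzero traveling wave. There is $\de>0$ such that the following holds for every solution $u$ on $[0,\infty)$ which satisfies, for some function $y$,
\begin{equation}\label{orb}
\|\vec u(t,\cdot+y(t))-\vec\vp\|_X\le\de,\qquad t\ge0 .
\end{equation}
\begin{enumerate}
\item Every sequence $t_n\to\infty$ has a subsequence along which $\vec u(t_n,\cdot+y(t_n))$ converges in $X_{loc}$ to the data of a traveling wave.
\item Assume also that $0<|c_0|<\sqrt2$, that $\ker H$ is spanned by $\vp'$, and that $|c_0|\ne\omega^*(H)$. Then there are a traveling wave $\vp_\infty(x-c_\infty t)$ and a function $\tilde y$ such that, as $t\to\infty$,
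\begin{equation}\label{conv}
\vec u(t,\cdot+\tilde y(t))\to\vec\vp_\infty\ \text{ in } X_{loc},\qquad\tilde y(t)/t\to c_\infty .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:2}
Let $V\in\cg_\rho$. Suppose that $H$ has exactly one negative eigenvalue, which is simple, that $\ker H$ is spanned by $\vp'$, and that $\omega^*(H)<|c_0|<\sqrt2$. Then all data close to $\vec\vp$ in $X$ give global solutions satisfying \eqref{conv}.
\end{corollary}

\noindent{\bf Remarks:}
\begin{itemize}
\item For these models, the strict form of the linear criterion \eqref{index} therefore implies asymptotic stability, whatever the internal modes and resonances may be.
\item Theorem \ref{th:as} also applies to unstable waves. It then describes the solutions which stay near the orbit.
\end{itemize}

We prove Theorem \ref{th:liou} in Section \ref{sec:liou}. The main new step is Proposition \ref{pr:main}. It is combined with Fort's argument on generic continuity \cite{Fort}, and with a smoothing effect for non-radiating solutions of the kind used in \cite{Tao}. In Section \ref{sec:res} we deduce Theorem \ref{th:res} by means of invariant measures on the space of trajectories. Section \ref{sec:as} contains the proof of Theorem \ref{th:as}. There we follow the strategy of Martel and Merle \cite{MM}, which reduces asymptotic stability to a Liouville property. A unique continuation lemma is proved in the Appendix.

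\section{Proof of Theorem \ref{th:liou}}\label{sec:liou}

\subsection{Some linear estimates and a space of trajectories}\label{sec:lin}
We have $\Om''(\xi)>0$ for $\xi\ne0$. For $|\xi|\ge1$ we also have $\sqrt2|\xi|\le|\Om'(\xi)|\le2|\xi|$ and $\Om''(\xi)\ge1/2$. Consider the kernels
$$
k(t,x)=\int p(\xi/\mu)e^{i(x\xi-t\Om(\xi))}\,d\xi,\qquad p\in C_c^\infty(\R).
$$
Here either $\mu=1$, or else $\mu\ge2$ and $p$ is supported in $\frac12\le|\xi|\le2$. We call the latter the dyadic case. The constants below depend on $p$ only through its support and bounds on its derivatives.

\begin{lemma}\label{le:lin}
\begin{enumerate}
\item[(a)] If $|x-t\Om'(\xi)|\ge\ka(|x|+\mu|t|)$ on the support of $p(\cdot/\mu)$, then $|k|\le C_{M,\ka}\,\mu(1+\mu|x|+\mu^2|t|)^{-M}$ for all $M$. In the dyadic case this applies if $|x|\le\mu|t|/2$ or $|x|\ge8\mu|t|$.
\item[(b)] In the dyadic case, $|k|\le C\mu(1+\mu|x|+\mu^2|t|)^{-1/2}$ everywhere.
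\item[(c)] If $b\in L^1$, then $\int b(\xi)e^{i(x\xi-t\Om(\xi))}d\xi\to0$ as $|t|+|x|\to\infty$.
\item[(d)] $\|\int_IS(\pm t)G(t)\,dt\|\le C\|G\|_{L^{4/3}(I;L^1)}$ for intervals $I\subset[-1,1]$.
\item[(e)] $\|S(t)f\|_{L^\infty_xL^2_t}\le CK^{-1/2}\|f\|$ if $\hat f$ is supported in $|\xi|\ge K\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
These estimates are standard. Part (a) follows by integration by parts in $\xi/\mu$. Part (b) follows from (a) and van der Corput's lemma \cite[Ch.~VIII]{St}. The same two tools give (c) for $b\in C_c^\infty(\R\setminus\{0\})$, and such $b$ are dense. Part (d) is dual to the $L^4_tL^\infty_x$ Strichartz estimate for $e^{it\p_x^2}$, see \cite{KPV}. On bounded time intervals that estimate carries over to $S(t)$ by Duhamel's formula, since $\Om+\p_x^2$ is bounded. For (e), use $\Om(\xi)$ as the variable of integration on each half-line, and apply Plancherel's theorem in $t$.
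\end{proof}

For $R\ge1$ let $\Gamma_R=\{(t,x):|x|\le R(1+|t|)\}$. High frequencies leave this cone quickly. Indeed, let $|t|,|x|\le T$, $\mu\ge4R$ and $A=4(T+R+RT)$. If $(s,y)\in\Gamma_R$ and $|t-s|\ge A/\mu$, then
$$|x-y|\le A/4+R|t-s|\le\mu|t-s|/2 .$$
So in the dyadic case, (a) gives for every $M$
\begin{equation}\label{esc}
\int_{|t-s|\ge A/\mu}\big\|\mathbf 1_{\Gamma_R}(s,y)\,k(t-s,x-y)\big\|_{L^2_y}\,ds\le C_{M,R,T}\,\mu^{-M}.
\end{equation}
The same holds for $k(s-t,y-x)$.

Next, let $\cb_R$ be the set of maps $\psi:\R\to L^2$ such that
$$
\|\psi(t)\|\le R,\qquad\|\psi(t)-\psi(s)\|_{H^{-2}}\le R|t-s| .
$$
We give it the topology of weak $L^2$ convergence at each $t$. By the Arzel\`a--Ascoli theorem it is compact and metrizable, and we fix a metric. The translations $\tau_{s,y}\psi=\psi(\cdot+s,\cdot+y)$ define a continuous action of $\R^2$ on $\cb_R$. A solution with $\|\psi(t)\|\le B$, extended by the linear flow outside its interval of definition, belongs to $\cb_R$ for some $R=R(B,V)$.

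By interpolation, the functions $Ju$, $\psi\in\cb_R$, are uniformly bounded and uniformly H\"older continuous on $\R^2$. Thus $\psi_n\to\psi$ implies $Ju_n\to Ju$ locally uniformly. Taking weak limits in \eqref{duh}, we obtain a fact that we use repeatedly. {\it If $V_n\to V$ in $C^2$, $\psi_n\to\psi$ in $\cb_R$, and $\psi_n$ solves the equation with potential $V_n$ on intervals exhausting $\R$, then $\psi$ solves \eqref{beam} on $\R$.}

\subsection{Reduction to four propositions}
The equation has infinite speed of propagation. Nevertheless, the region in which it is nonlinear spreads at a finite speed.

\begin{proposition}\label{pr:cone}
Let $V\in\cv_\rho$ and $B>0$. There is $C_0$ such that every solution on $\R$ with $\|\psi(t)\|\le B$ satisfies $|Ju|\le\rho/2$ for $|x|\ge R_0+C_0|t|$, with some $R_0=R_0(u)$.
\end{proposition}

\begin{proposition}\label{pr:smooth}
Let $V\in\cv_\rho$ and $R,T,B\ge1$. Suppose that $i\psi_t=\Om\psi+F$ for $t\le T$, where $F$ is real and supported in $\Gamma_R$, and $\|\psi(t)\|+\|F(t)\|\le B$. Suppose also that \eqref{NR} holds as $t\to-\infty$ with $K=2R$, and that $F=N_V(u)$ for $|t|\le T$.

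Then $u$ is smooth in $(-T,T)\times\R$. On each compact subset, each derivative of $u$ is bounded in terms of $R,T,B$ and local bounds on the derivatives of $V$.
\end{proposition}

In particular, non-radiating solutions are smooth when $V\in\cv_\rho$.

\begin{proposition}\label{pr:main}
There is a dense $G_\de$ set $\cg_\rho\subset\cv_\rho$ such that, for $V\in\cg_\rho$, every non-radiating solution satisfies
\begin{equation}\label{det}
u_tu_{xx}-u_xu_{tx}=0\qquad\text{wherever}\quad|Ju|>\rho .
\end{equation}
\end{proposition}

\begin{proposition}\label{pr:rigid}
Let $V\in\cv_\rho$. A smooth solution which satisfies \eqref{det} and $\sup|Ju|>\rho$ is a traveling wave.
\end{proposition}

Theorem \ref{th:liou} follows at once from these statements.

\subsection{Proof of Proposition \ref{pr:cone}}
Let $\Pi$ be a smooth, real, even frequency cutoff, equal to one on $|\xi|\le K$. Since $\|(1-\Pi)Ju\|_{L^\infty}\le CK^{-1/2}B$, we may fix $K$ so that this is at most $\rho/4$. The operator $\Pi J\Om^{-1}S(t)$ is convolution with a kernel $k(t,\cdot)$, bounded in $L^2$. By Lemma \ref{le:lin}(a), there is $c_1$ such that
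$$
\|k(t,\cdot)\|_{L^2(|x|\ge r)}\le C(1+r)^{-2}\qquad\text{for}\quad r\ge c_1|t| .
$$
Let $C_0\ge c_1$ and $t\ge0$. Suppose that $N_V(u(s))$ is supported in $|y|\le R_0+C_0s$ for $0\le s<t$. We use \eqref{duh} and split $\psi(0)$ at $|y|=R_0/2$. For $|x|\ge R_0+C_0t$ this gives
$$
|\Pi Ju(t,x)|\le C\|\psi(0)\|_{L^2(|y|>R_0/2)}+CR_0^{-2}+C\int_0^t(1+C_0(t-s))^{-2}ds,
$$
where $C=C(V,B,\rho)$. Choose $C_0$ so that the last term is at most $\rho/8$. Then choose $R_0$ so that the sum of the first two is at most $\rho/8$. We obtain $|Ju(t,x)|\le\rho/2$.

Thus the bound $\rho/2$ holds in the exterior region at $t=0$, and it holds up to time $t$ whenever the bound $\rho$ does. Since $Ju$ is uniformly continuous, it holds for all $t\ge0$. Negative times are treated in the same way.\qed

\subsection{Proof of Proposition \ref{pr:smooth}}
Let $P_\mu$ be the Littlewood--Paley projections, with $\mu>4R$. We test Duhamel's formula against $P_\mu f$, $f\in C_c^\infty$, and let the initial time tend to $-\infty$. By \eqref{NR},
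$$
P_\mu\psi(t)=-i\int_{-\infty}^tP_\mu S(t-s)F(s)\,ds,
$$
and the integral converges locally in $x$ by \eqref{esc}. The same is true with $\p_x^lP_\mu$ or $\p_x^l\Om^{-1}P_\mu$ in place of $P_\mu$.

Suppose that $F(t)$ is bounded in $H^\si(\R)$ on compact subintervals of $(-T,T]$. This is true for $\si=0$. Fix such a subinterval and a bounded interval $I$ in $x$. By \eqref{esc}, the times $s\le t-A/\mu$ contribute $O(\mu^{-M})$ on $I$, for every $M$. For the remaining times, $\|P_\mu F(s)\|\le C\mu^{-\si}$ when $\mu$ is large. Hence, for all $l\ge0$,
$$
\mu^2\|\p_x^lP_\mu u(t)\|_{L^2(I)}+\|\p_x^lP_\mu u_t(t)\|_{L^2(I)}\le C_l\,\mu^{l-1-\si}.
$$
We interpolate in $l$ and sum over dyadic $\mu$. The low frequencies are controlled by $B$. It follows that $\vec u(t)$ is bounded in $H^{\si+5/2}_{loc}\times H^{\si+1/2}_{loc}$. Then $F=J^*\nabla V(Ju)$, which is supported in $\Gamma_R$, is bounded in $H^{\si+1/2}(\R)$.

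By induction, all $x$ derivatives of $u$ and $u_t$ are locally bounded. The higher $t$ derivatives are obtained from \eqref{beam}. All bounds depend only on the stated quantities.\qed

\subsection{Proof of Proposition \ref{pr:main}}

\subsubsection{The set $\cg_\rho$}
For an integer $R\ge1$, let $\ck_R(V)$ be the set of solutions $\psi\in\cb_R$ on $\R$ which satisfy $|Ju|\le\rho/2$ outside $\Gamma_R$, and \eqref{NR} with $K=2R$. By Proposition \ref{pr:cone}, every non-radiating solution lies in some $\ck_R(V)$.

The graph of $\ck_R$ is closed in $\cv_\rho\times\cb_R$. Indeed, for $f$ as in \eqref{NR}, the function $S(t)f$ decays rapidly on $\Gamma_R$ by Lemma \ref{le:lin}(a). By \eqref{pair}, $|\dpr{\psi(t)}{S(t)f}|\le C/|t|$ for $\psi\in\ck_R(V)$, locally uniformly in $V$. This bound passes to limits.

Let $Q$ run over the closed balls of $\cb_R$ with rational radii and centers in a countable dense set. Since $\cb_R$ is compact, each set $\{V:\ck_R(V)\cap Q\ne\emptyset\}$ is closed. Its boundary is therefore closed and nowhere dense. We define $\cg_\rho$ as the complement of the union of all these boundaries. It is a dense $G_\de$, and by construction it has the following property:
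\begin{equation}\label{lsc}
\begin{gathered}
\text{if } V\in\cg_\rho,\ \psi\in\ck_R(V)\text{ and }V_n\to V\text{ in }\cv_\rho,\\
\text{then for large $n$ there are }\psi_n\in\ck_R(V_n)\text{ with }\psi_n\to\psi .
\end{gathered}
\end{equation}
Let $V\in\cg_\rho$, and suppose that a non-radiating solution $u$ violates \eqref{det}. We shall contradict \eqref{lsc}. Write $Z=Ju$.

\subsubsection{Choice of a circle}
The set where $|Z|>\rho$ and $\det(Z_t,Z_x)\ne0$ is open and nonempty. Since $Z_x=(u_x,u_{xx})\neq0$ there, it contains a point $(t_0,x_0)$ with $u_x\ne0$. Let $\nu$ be a unit vector orthogonal to $Z_x(t_0,x_0)$, so that $\nu\cdot Z_t(t_0,x_0)\ne0$. Put
$$
z_*=Z(t_0,x_0)+r_0\nu,\qquad q=|Z-z_*|^2 .
$$
For small $r_0>0$, the disc $|z-z_*|\le2r_0$ stays at a fixed positive distance from the disc $|z|\le\rho$ and from the axis $z_2=0$. The set $\{|t-t_0|\le2,\ q\le4r_0^2\}$ then lies in a fixed compact set, by Proposition \ref{pr:cone}. On it,
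$$
q_{xx}=2|Z_x|^2+2(Z-z_*)\cdot Z_{xx}\ge2u_x^2-Cr_0>0,
$$
once $r_0$ is small enough.

At $(t_0,x_0)$ we have $q=r_0^2$, $q_x=0$ and $q_t\ne0$. So near this point, $q_x=0$ defines a curve along which $q$ is strictly monotone. By Sard's theorem, the curve contains a nearby point at which the value $q=r^2$ is a regular value of $q$. We translate this point to the origin, and then choose $R$ with $\psi\in\ck_R(V)$. Set
$$
g(z)=|z-z_*|^2-r^2,\qquad\ga=g(Z),\qquad\Sigma=\{\ga=0,\ |t|\le1\}.
$$
The set $\Sigma$ is compact, and
\begin{equation}\label{geom}
\nabla_{t,x}\ga\ne0\ \text{ and }\ \ga_{xx}>0\ \text{ on }\Sigma,\qquad\ga(0,0)=\ga_x(0,0)=0 .
\end{equation}
At the origin, $\nabla g(Z)$ is a nonzero vector orthogonal to $(u_x,u_{xx})$, and $u_x\ne0$. Therefore
\begin{equation}\label{g2}
\p_2g(Z(0,0))\ne0 .
\end{equation}

\subsubsection{The perturbation}
Fix a smooth nondecreasing function $h$ with $h=-1$ on $(-\infty,-1]$ and $h=0$ on $[1,\infty)$. For large dyadic $\mu$, let
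$$
V_\mu=V+\ve_\mu\,h(\mu^3g).
$$
Here $\ve_\mu>0$ is a sequence, to be chosen later, which decays faster than every power of $\mu$. Then $V_\mu\to V$ in $\cv_\rho$. By \eqref{lsc}, there are $\psi_\mu\in\ck_R(V_\mu)$ with $\psi_\mu\to\psi$. By Proposition \ref{pr:smooth}, $Z_\mu:=Ju_\mu\to Z$ and $\ga_\mu:=g(Z_\mu)\to\ga$ in $C^\infty_{loc}(\R^2)$. We have
$$
\nabla V_\mu(Z_\mu)=\nabla V(Z_\mu)+\ve_\mu G_\mu,\qquad G_\mu:=\mu^3h'(\mu^3\ga_\mu)\nabla g(Z_\mu).
$$
The function $G_\mu$ is supported in $\Gamma_R\cap\{|\ga_\mu|\le\mu^{-3}\}$.

By \eqref{geom}, we can cover $\Sigma$ by finitely many open rectangles such that, on each of them and for large $\mu$, $\p_x^2\ga_\mu$ and one of $|\p_t\ga_\mu|$, $|\p_x\ga_\mu|$ are bounded below by a positive constant. For large $\mu$, these rectangles cover the part of the support of $G_\mu$ in $|t|\le1$. This part thus has area $O(\mu^{-3})$, and its sections at fixed $t$ have length $O(\mu^{-3/2})$. On $|t|\le1$ we conclude that
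\begin{equation}\label{Gbd}
\|G_\mu\|_{L^{4/3}_tL^1_x}\le\|G_\mu\|_{L^1_tL^1_x}^{3/4}\|G_\mu\|_{L^\infty_tL^1_x}^{1/4}\le C\mu^{3/8}.
\end{equation}

Since $\ga_t\ga_{xx}\ne0$ at the origin, there are points $(t_\mu,x_\mu)\to(0,0)$ at which $\ga_\mu=\p_x\ga_\mu=0$. We test the equation against a linear wave focused there. Fix a smooth $p\ge0$ supported in $[1,2]$ with $\int p=1$, and let
$$
\Psi(t,x)=\mu^{-2}\int p(\xi/\mu)e^{i((x-x_\mu)\xi-(t-t_\mu)\Om(\xi))}\,d\xi,\qquad
I_\mu=\iint_{|t|\le1/2}G_\mu\cdot J\Psi\,dx\,dt .
$$
The components of $\mu J\Psi$ are translates of dyadic kernels, to which Lemma \ref{le:lin} applies. Since $\|J\Psi(t)\|\le C\mu^{-1/2}$, \eqref{esc} gives
\begin{equation}\label{Psibd}
\|\mathbf 1_{\Gamma_R}J\Psi\|_{L^1_tL^2_x}\le C\mu^{-3/2}.
\end{equation}
We now estimate $I_\mu$ in two incompatible ways.

\subsubsection{The upper bound}
We claim that, for a suitable choice of $\ve_\mu$,
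\begin{equation}\label{upper}
I_\mu=O(\mu^{-9/8}).
\end{equation}
Integrate \eqref{pair} over $\R$ and use \eqref{NR} for $\psi_\mu$. Since $N_{V_\mu}(u_\mu)$ is real, we get
\begin{equation}\label{zero}
\iint_{\R^2}\nabla V_\mu(Z_\mu)\cdot J\Psi\,dx\,dt=0 .
\end{equation}
All the functions $Z_\mu$ take values in one ball, determined by $R$. In the rest of this step we cut $V$ off outside that ball, so that it has compact support.

Let $\tilde\psi_\mu$ be equal to $\psi_\mu$ for $t\le-1$, and solve the equation with the \emph{unperturbed} potential $V$ for $-1\le t\le1$. By \eqref{Nbd} it exists and has norm at most $C(V,R)$. Write $\tilde Z_\mu=J\tilde u_\mu$. Formula \eqref{diff}, Lemma \ref{le:lin}(d), \eqref{Gbd} and Gronwall's inequality give
\begin{equation}\label{close}
\sup_{|t|\le1}\|Z_\mu(t)-\tilde Z_\mu(t)\|\le C\ve_\mu\mu^{3/8}.
\end{equation}
This difference is bounded in $H^1$, so it also tends to zero uniformly. Let $\mu$ be so large that
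\begin{equation}\label{large}
|Z_\mu-\tilde Z_\mu|\le\rho/2,\qquad\|V_\mu-V\|_{C^2}\le1,\qquad|t_\mu|,|x_\mu|\le1/4 .
\end{equation}
Then $\nabla V(\tilde Z_\mu)$ is supported in $\Gamma_R$, and Proposition \ref{pr:smooth} applies to $\tilde\psi_\mu$ with $T=1$ and $B=B(V,R)$. So for $|t|\le1/2$, the norm of $\nabla V(\tilde Z_\mu(t))$ in $H^M$ is bounded in terms of $V$, $R$ and $M$ alone.

In \eqref{zero}, the region $|t|>1/2$ contributes $O(\mu^{-M})$, by \eqref{esc}. For $|t|\le1/2$ we write
$$
\nabla V_\mu(Z_\mu)=\nabla V(\tilde Z_\mu)+[\nabla V(Z_\mu)-\nabla V(\tilde Z_\mu)]+\ve_\mu G_\mu .
$$
The first term contributes $O(\mu^{-M})$, because $\Psi$ has only frequencies $\xi\ge\mu$. The second contributes $O(\ve_\mu\mu^{3/8-3/2})$, by \eqref{Psibd} and \eqref{close}. Hence
$$
\ve_\mu|I_\mu|\le e(\mu)+C\ve_\mu\mu^{-9/8},\qquad e(\mu):=\inf_MC_M\mu^{-M}.
$$
{\it The constants $C_M$ depend only on $V$, $R$, $p$ and $M$, and not on the sequence $\ve_\mu$.} That sequence affects only the value of $\mu$ from which \eqref{large} and the estimates above hold. We may therefore choose $\ve_\mu=\mu^2e(\mu)+e^{-\mu}$, which does decay faster than every power. This proves \eqref{upper}.

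\subsubsection{The lower bound}
We claim that
\begin{equation}\label{lower}
\lim_{\mu\to\infty}\mu I_\mu\ \text{ exists and is not zero.}
\end{equation}
By \eqref{geom}, the function $\ga(0,\cdot)$ has finitely many zeros $x^0=0,x^1,\dots,x^l$. Take smooth cutoffs $\chi_j$ with small disjoint supports, equal to one near $(0,x^j)$, and put $I^j=\iint\chi_jG_\mu\cdot J\Psi$. By \eqref{esc}, the region $|t-t_\mu|\ge A/\mu$ contributes $O(\mu^{-2})$ to $I_\mu$ and to each $I^j$. On the rest of the support of $G_\mu$ we have $\sum\chi_j=1$ for large $\mu$. So $I_\mu=\sum_jI^j+O(\mu^{-2})$. By Lemma \ref{le:lin}(b),
\begin{equation}\label{off}
|J\Psi|\le C\mu^{-1/2}\quad\text{on the support of }\chi_j,\quad j\ne0 .
\end{equation}

\emph{Transversal crossings.} If $\ga_x(0,x^j)\ne0$, then $j\ne0$ and $\int\chi_j|G_\mu|\,dx\le C$ for each $t$. Integrating over $|t-t_\mu|\le A/\mu$ and using \eqref{off}, we get $I^j=O(\mu^{-3/2})$.

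\emph{Tangencies.} If $\ga_x(0,x^j)=0$, then $\ga_t(0,x^j)\ne0$. Near this point, each level set $\{\ga_\mu=\si\}$ with $|\si|\le\mu^{-3}$ is a graph $t=T_{\mu,\si}(x)$ over a fixed interval about $x^j$. As $\mu\to\infty$, these graphs converge smoothly to $\{\ga=0\}$. At $x^j$ the limit has slope zero and second derivative $-\ga_{xx}/\ga_t\ne0$. We may thus assume that $|T_{\mu,\si}''|\ge\ka>0$, and that $T_{\mu,\si}'$ has a unique zero $x_*$. Taking $\si=\ga_\mu$ as a variable in place of $t$, we find
$$
I^j=\int\mu^3h'(\mu^3\si)L^j(\si)\,d\si,\qquad
L^j(\si)=\int a(x)\cdot J\Psi(T_{\mu,\si}(x),x)\,dx .
$$
Here $a$ is the restriction of $\chi_j\nabla g(Z_\mu)/|\p_t\ga_\mu|$ to the graph, and it is bounded in $C^1$. Since $\mu^3h'(\mu^3\si)\,d\si$ is a probability measure, it suffices to study $L^j(\si)$ uniformly for $|\si|\le\mu^{-3}$.

Let $j\ne0$. By \eqref{off}, the interval $|x-x_*|\le\mu^{-3/4}$ contributes $O(\mu^{-5/4})$. Outside it, we insert the definition of $\Psi$ and integrate in $x$ first. The phase $x\xi-T_{\mu,\si}(x)\Om(\xi)$ has a monotone derivative, of size at least $\ka\mu^{5/4}-2\mu$. By van der Corput's first derivative test, the $x$ integral is $O(\mu^{-5/4})$. Since $\mu^{-2}\int(1+|\xi|)p(\xi/\mu)\,d\xi\le C$, we get $L^j=O(\mu^{-5/4})$.

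\emph{The focus.} Let $j=0$. We have $T_{\mu,0}(x_\mu)=t_\mu$, $T_{\mu,0}'(x_\mu)=0$ and $T_{\mu,\si}-T_{\mu,0}=O(\mu^{-3})$. Substitute $x=x_\mu+Y/\mu$, and put $s=\mu^2(T_{\mu,\si}(x)-t_\mu)$. Then $|s|\ge\ka Y^2/2-1$ and, for fixed $Y$,
$$
s\to bY^2,\qquad b:=-\frac{\ga_{xx}(0,0)}{2\ga_t(0,0)}\ne0 .
$$
For large $|Y|$ we have $|Y|\le|s|/2$. So Lemma \ref{le:lin}(a) gives $|J\Psi|\le C(1+|Y|)^{-2}$ along the graph. Also $\Psi=O(\mu^{-1})$ and $\mu^{-2}\Om(\mu\zeta)\to\zeta^2$. By dominated convergence,
$$
\mu L^0(\si)\to\frac{\p_2g(Z(0,0))}{|\ga_t(0,0)|}\int_\R\int_1^2i\zeta p(\zeta)e^{i(\zeta Y-b\zeta^2Y^2)}\,d\zeta\,dY .
$$
To evaluate this, restrict to $|Y|\le\La$, exchange the integrals, substitute $w=\zeta Y$, and let $\La\to\infty$. The double integral equals the Fresnel integral $i\int_\R e^{i(w-bw^2)}dw$, whose modulus is $\sqrt{\pi/|b|}$. Together with \eqref{g2}, this proves \eqref{lower}.

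Since \eqref{lower} contradicts \eqref{upper}, Proposition \ref{pr:main} is proved.\qed

\subsection{Proof of Proposition \ref{pr:rigid}}
We need the following lemma, which is proved in the Appendix.

\begin{lemma}\label{le:uc}
Let $w$ be smooth and real on $\R^2$. Suppose that on each compact set
$$|w_{tt}+w_{xxxx}|\le C(|w|+|w_x|+|w_{xx}|).$$
If $w$ vanishes on a nonempty open rectangle $I\times I'$, then it vanishes on $I\times\R$.
\end{lemma}

Let $Z=Ju$ and $O=\{|Z|>\rho,\ u_x\ne0\}$. This open set is not empty. Indeed, $|Z(t,\cdot)|$ is not constant on a component of $\{x:|Z(t,x)|>\rho\}$, so $u_x$ does not vanish identically there.

On $O$ put $c=-u_t/u_x$. By \eqref{det}, $c_x=0$. So locally $c$ is a function of $t$, the field $\p_t+c\p_x$ annihilates $u$ and all of its $x$ derivatives, and $u_{tt}=c^2u_{xx}-c_tu_x$. Applying this field to \eqref{beam}, we obtain
$$
(c^2)_t\,u_{xx}=c_{tt}\,u_x\qquad\text{on }O .
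$$
Fix $t$ and a component $(x_1,x_2)$ of $\{x:(t,x)\in O\}$. It is bounded, and the coefficients $(c^2)_t$ and $c_{tt}$ are constant on it.

Suppose that $(c^2)_t\ne0$. Then $u_x=ae^{\lambda x}$ on this interval, with $a\ne0$. So $u_x$ does not vanish at the endpoints, and we must have $|Z|=\rho$ at both of them. But $Z_x=u_x\,(1,\lambda)$, so $Z$ moves monotonically along a straight segment between these two points. This gives $|Z|\le\rho$ on $(x_1,x_2)$, a contradiction.

Hence $c^2$, and with it $c$, is locally constant on $O$. For some constant $c$, the function $w=u_t+cu_x$ thus vanishes on a rectangle $I\times I'$. It solves the linearized equation
$$
w_{tt}+w_{xxxx}+w+J^*\nabla^2V(Z)Jw=0 .
$$
By Lemma \ref{le:uc}, $w=0$ on $I\times\R$. So $u=\vp(x-ct)$ for $t\in I$, and then for all $t$ by uniqueness.\qed

\section{Proof of Theorem \ref{th:res}}\label{sec:res}

We record a solution through the distribution of all of its space-time translates. As in the compactification of Mukherjee and Varadhan \cite{MV}, this keeps track of all the separating pieces at once.

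Let $\ct_R\subset\cb_R$ consist of the maps of the form $\psi_0(x-ct)$, including $0$. This set is closed. Indeed, $|c|\,\|\psi_0'\|_{H^{-2}}\le R$, so a convergent sequence with $|c_n|\to\infty$ has limit $0$. The solutions in $\ct_R$ are the traveling waves.

Call a Radon measure $m$ on the locally compact space $\cb_R\setminus\{0\}$ \emph{admissible} if
\begin{equation}\label{adm}
\int|\dpr{\psi(t)}{f}|^2\,dm(\psi)\le R^2\|\hat f\|_{L^\infty}^2
\end{equation}
for all $t$ and all Schwartz functions $f$. Each $\psi\ne0$ has a neighborhood on which one of these integrands is bounded below by a positive constant. So admissible measures are uniformly bounded on compact sets, and they form a vaguely compact family. By Plancherel's theorem, $\int_\R\de_{\tau_{s,y}\psi}\,dy$ is admissible for every $s$ and every nonzero $\psi\in\cb_R$.

Let $\cm_R(V)$ be the set of admissible measures which are invariant under all $\tau_{s,y}$ and supported on solutions of \eqref{beam} on $\R$. We define
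$$
\cg^k=\{V\in\cv^k:\ m(\cb_R\setminus\ct_R)=0\ \text{ for all integers }R\ge1\text{ and all }m\in\cm_R(V)\}.
$$
For $\psi\in\cb_R$, we also introduce the continuous function
$$
\Delta_\psi(t)=\sup_{y\in\R}\dist(\tau_{t,y}\psi,\ct_R).
$$

\begin{proposition}\label{pr:meas}
The set $\cg^k$ contains every $\cg_\rho$, and it is a dense $G_\de$ in $\cv^k$.
\end{proposition}

\begin{proposition}\label{pr:time}
Let $V\in\cg^k$, let $R\ge1$ be an integer, and let $\de>0$. If $T$ is large enough, then every $\psi\in\cb_R$ which solves \eqref{beam} on $[0,T]$ satisfies $|\{t\in[0,T]:\Delta_\psi(t)>\de\}|\le\de T$.
\end{proposition}

\begin{proposition}\label{pr:prof}
Let $V\in\cv^2$, $R\ge1$ and $\ve>0$. There is $\de>0$ such that, if $\psi\in\cb_R$ solves \eqref{beam} for $|t|\le1/\de$ and $\Delta_\psi(0)\le\de$, then $u$ is $\ve$-resolved at time $0$.
\end{proposition}

Theorem \ref{th:res} follows. Indeed, take $R=R(B,V)$ as in Section \ref{sec:lin} and $\de\le\ve/2$ as in Proposition \ref{pr:prof}. For large $T$, the exceptional times have measure at most $\de T+2/\de\le\ve T$.

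For Corollary \ref{cor:1}, note that for each fixed $\ve$ the exceptional times have density zero. A diagonal argument gives $\mathcal D$ and $\ve(t)$. If $u$ is periodic up to translations, then $\Delta_\psi$ is periodic and continuous. By Proposition \ref{pr:time} it vanishes identically, so $\psi\in\ct_R$.

\subsection{Proof of Proposition \ref{pr:meas}}

\subsubsection{Invariant measures carry no radiation}
Let $V\in\cg_\rho$ and $m\in\cm_R(V)$.

\medskip
\noindent{\bf Claim:} Let $a\in L^2(m)$ be a Borel function on the set of solutions in $\cb_R$. Suppose that for each such $\psi$ there is $b\in L^1\cap L^2$ with
$$
a(\tau_{s,y}\psi)=\int b(\xi)e^{i(y\xi-s\Om(\xi))}\,d\xi\qquad\text{for all }(s,y).
$$
Then $a=0$ almost everywhere.
\medskip

We use the mass transport principle, familiar from percolation theory \cite{BLPS}. For $\de>0$, let $Q_\de$ be the set of $\psi$ such that $|a(\psi)|>\de$ and $\{w\in\R^2:|a(\tau_w\psi)|>\de\}$ has area at most $n$, where $n$ is a given integer. The set $\{w:\tau_w\psi\in Q_\de\}$ has area at most $n$ for every $\psi$. By invariance and Tonelli's theorem,
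$$
\int_{Q_\de}\int_{\R^2}|a(\tau_w\psi)|^2\,dw\,dm=\int|a(\psi)|^2\int_{\R^2}\mathbf 1_{Q_\de}(\tau_{-w}\psi)\,dw\,dm\le n\|a\|_{L^2(m)}^2 .
$$
The inner integral on the left is infinite, because $\int|a(\tau_{s,y}\psi)|^2dy=2\pi\|b\|^2>0$ for every $s$. So $m(Q_\de)=0$. By Lemma \ref{le:lin}(c), every $\psi$ with $|a(\psi)|>\de$ lies in $Q_\de$ for some $n$. This proves the Claim.

Let $C_0=C_0(V,R)$ be given by Proposition \ref{pr:cone}, and let $\hat f\in C_c^\infty(\{|\xi|>1+C_0\})$. By \eqref{pair} and Lemma \ref{le:lin}(a), the limit
$$
a(\psi)=\lim_{t\to+\infty}\dpr{\psi(t)}{S(t)f}
$$
exists for every solution in $\cb_R$. By \eqref{adm} and Fatou's lemma, $a\in L^2(m)$. If $\psi_+$ is a weak limit point of $S(-t)\psi(t)$ as $t\to+\infty$, then $a(\tau_{s,y}\psi)=\dpr{S(s)\psi_+}{f(\cdot-y)}$. So the Claim applies, and $a=0$ almost everywhere. We do the same for $t\to-\infty$, and let $f$ run over a countable $L^2$ dense family. It follows that almost every $\psi$ is non-radiating.

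Next, let $f$ be any Schwartz function. Put $a(\psi)=\dpr{\psi(0)}{f}$ if $\sup|Ju|\le\rho$, and $a(\psi)=0$ otherwise. In the first case $\psi$ is a linear wave, so the Claim applies again. Hence $\sup|Ju|>\rho$ for almost every $\psi\ne0$. By Theorem \ref{th:liou}, almost every $\psi$ is a traveling wave. Thus $\cg_\rho\subset\cg^k$.

\subsubsection{Density}
Let $V\in\cv^k$, and let $\chi\in C_c^\infty(\R^2)$ equal one near the origin. By Taylor's formula, $(1-\chi(\cdot/r))V\to V$ in $\cv^k$ as $r\to0$. By a partition of unity and mollification, a $C^k$ function vanishing near the origin is a limit in $C^k(\R^2)$ of smooth functions vanishing near the origin. So $\bigcup_\rho\cv_\rho$ is dense in $\cv^k$, and hence so is $\bigcup_\rho\cg_\rho$.

\subsubsection{The $G_\de$ property}
Let $\Phi_n=(\dist(\cdot,\ct_R)-1/n)_+$. This function is continuous and has compact support in $\cb_R\setminus\{0\}$. If $V_j\to V$ and $m_j\in\cm_R(V_j)$, then a subsequence of $m_j$ converges vaguely. The limit is admissible and invariant. Every point of its support is a limit of solutions for the potentials $V_j$, so the limit belongs to $\cm_R(V)$. Therefore the sets
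$$
\Big\{V:\ \int\Phi_n\,dm\ge1/l\ \text{ for some }m\in\cm_R(V)\Big\},\qquad R,n,l\in\mathbf N,
$$
are closed. Their union is the complement of $\cg^k$.\qed

\subsection{Proof of Proposition \ref{pr:time}}
Suppose that the conclusion fails for solutions $\psi_j$ on $[0,T_j]$, with $T_j\to\infty$. The measures
$$
m_j=\frac1{T_j}\int_0^{T_j}\int_\R\de_{\tau_{t,y}\psi_j}\,dy\,dt
$$
are admissible. Let $m$ be a vague limit point. For $\Phi\in C_c(\cb_R\setminus\{0\})$, the integrals $\int|\Phi(\tau_{t,y}\psi_j)|\,dy$ are bounded uniformly in $t$ and $j$. So $\int(\Phi\circ\tau_{s,y}-\Phi)\,dm_j=O(|s|/T_j)$, and $m$ is invariant.

If $\psi\ne0$ is not a solution, then it has a compact neighborhood $Q\not\ni0$, no element of which solves \eqref{beam} on some fixed interval $[-\La,\La]$. Then $m_j(Q)\le C\La/T_j\to0$. Thus $m\in\cm_R(V)$.

Take $n>2/\de$. The translations act uniformly continuously on the compact space $\cb_R$. So there is $\ka>0$ such that $\Delta_{\psi_j}(t)>\de$ implies $\int\Phi_n(\tau_{t,y}\psi_j)\,dy\ge\ka$. It follows that $\int\Phi_n\,dm\ge\ka\de$, contrary to $V\in\cg^k$.\qed

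\subsection{Proof of Proposition \ref{pr:prof}}
Suppose that $\psi_n$ is a counterexample for $\de=1/n$. Then every limit point of a sequence $\tau_{0,y_n}\psi_n$ is a traveling wave. Put $\La=1/\ve$, and fix a small $\eta\in(0,1)$.

Suppose that, along a subsequence, we have points $y_n^1,\dots,y_n^l$ with $|y_n^i-y_n^j|\to\infty$ for $i\ne j$, such that $\tau_{0,y_n^j}\psi_n\to\psi^j$ and $\|Ju^j\|_{L^\infty}\ge\eta$. Put $r_n=\psi_n-\sum_j\tau_{0,-y_n^j}\psi^j$. Then $\tau_{0,y_n^j}r_n\to0$ for each $j$, and
$$
\|\psi_n(0)\|^2=\sum_j\|\psi^j(0)\|^2+\|r_n(0)\|^2+o(1).
$$
Thus $l\le CR^2/\eta^2$, and we choose such a configuration with $l\ge0$ maximal. Let $w_n=\Om^{-1}\Re r_n$. For large $n$,
\begin{equation}\label{rem}
|Jw_n|\le\eta\qquad\text{on }[-\La,\La]\times\R .
\end{equation}
Indeed, points at which this fails would move away from every $y_n^j$, and they would produce one more wave.

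Choose $A$ so large that, for $|t|\le\La$,
$$
\sum_j\Big(\|Ju^j(t)\|_{L^\infty(|x|>A)}+\|\vec u^{\,j}(t)\|_{X(|x|>A)}\Big)\le\eta,
$$
and let $I_j=[y_n^j-A,y_n^j+A]$. We claim that $\p_x^2u_n(\cdot,\cdot+y_n^j)\to\p_x^2u^j$ in $L^2([-\La,\La]\times[-A,A])$. By \eqref{duh}, Minkowski's inequality and Lemma \ref{le:lin}(e), the frequencies $|\xi|\ge K$ contribute $O(K^{-1/2})$ to this norm, uniformly in $n$. The part with frequencies $|\xi|<K$ converges pointwise and boundedly. This proves the claim.

It follows that $N_V(u_n)(\cdot,\cdot+y_n^j)\to N_V(u^j)$ in the same space. Outside $\bigcup I_j$ we have $|Ju_n|\le2\eta$, by \eqref{rem}. Using \eqref{Nbd} there, and for the tails of the waves, we obtain
$$
\limsup_n\Big\|N_V(u_n)-\sum_jN_V(u^j)(\cdot,\cdot-y_n^j)\Big\|_{L^1([-\La,\La];L^2)}\le C\La R\,\varpi(2\eta).
$$
By \eqref{duh}, the same bound holds for $\limsup_n\sup_{|t|\le\La}\|r_n(t)-S(t)r_n(0)\|$. Let $v$ be the linear wave corresponding to $S(t)r_n(0)$. By \eqref{rem}, for $|t|\le\La$,
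$$\|Jv(t)\|_{L^\infty}\le\eta+C\La R\,\varpi(2\eta)+o(1).$$
Since $\varpi(2\eta)\to0$ as $\eta\to0$, all the requirements of Definition \ref{def:res} hold for small $\eta$ and large $n$. This is a contradiction.\qed

\section{Proof of Theorem \ref{th:as}}\label{sec:as}

We have $\|J\vp\|_{L^\infty}>\rho$, since a linear ODE with constant coefficients has no nonzero $L^2$ solution. So for small $\de$, \eqref{orb} provides constants $A$ and $\rho_1>\rho$ such that
\begin{equation}\label{core}
|Ju(t,x)|\le\rho/2\ \text{ for }|x-y(t)|\ge A,\qquad\|Ju(t)\|_{L^\infty}\ge\rho_1 .
\end{equation}
Since $Ju$ is uniformly continuous, this gives $|y(t)-y(s)|\le2A$ when $|t-s|$ is small. Hence, for some $C_1\ge1$,
\begin{equation}\label{speed}
|y(t)-y(s)|\le C_1(1+|t-s|).
\end{equation}
Fix a weak limit point $\psi_+$ of $S(-t)\psi(t)$ as $t\to\infty$. We need the following propagation estimate, in the spirit of Enss \cite{En}.

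\begin{proposition}\label{pr:enss}
Suppose that $y(t)-y(s)\le v(t-s)+A_1$ for $t\ge s\ge0$. Let $\Pi=p(D/\mu)$, with $p,\mu$ as in Section \ref{sec:lin}, and suppose that $\Om'\ge v+\ka\mu$ on the support of $p(\cdot/\mu)$, where $\ka>0$. Then, for $t,B\ge0$,
$$
\|\Pi(\psi(t)-S(t)\psi(0))\|_{L^2(x<y(t)-B)}+\|\Pi(\psi(t)-S(t)\psi_+)\|_{L^2(x>y(t)+B)}\le\frac C{\mu(1+B)} .
$$
Moreover, $\|\Pi S(t)f\|_{L^2(x<y(t)+B)}\to0$ as $t\to\infty$, for every $f\in L^2$. The statements obtained by the reflection $x\to-x$ hold as well.
\end{proposition}

We prove it at the end of this section.

\subsection{Proof of (1)}
Let $t_n\to\infty$ and $y_n=y(t_n)$. Along a subsequence, $\tau_{t_n,y_n}\psi$ converges in some $\cb_R$ to a solution $\psi^\infty$ on $\R$. By \eqref{core}, $\|Ju^\infty(0)\|_{L^\infty}\ge\rho_1$. Let us show that $\psi^\infty$ is non-radiating.

Take $\hat f\in C_c^\infty(\{|\xi|>2C_1\})$ and put $a_n(t)=\dpr{\psi(t)}{S(t-t_n)f(\cdot-y_n)}$. By \eqref{pair}, \eqref{core}, \eqref{speed} and Lemma \ref{le:lin}(a), we have $|a_n'(t)|\le C(1+|t-t_n|)^{-2}$. The two end values are
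$$
a_n(0)=\dpr{S(t_n)\psi(0)}{f(\cdot-y_n)},\qquad a_n(\infty)=\dpr{S(t_n)\psi_+}{f(\cdot-y_n)},
$$
and both tend to zero by Lemma \ref{le:lin}(c). Therefore
$$
|\dpr{\psi^\infty(s)}{S(s)f}|=\lim_n|a_n(t_n+s)|\le C/|s| .
$$
By Theorem \ref{th:liou}, $\psi^\infty$ is a traveling wave.

It remains to improve the weak convergence. Let $P_\mu^\pm$ be the parts of $P_\mu$ with positive and negative frequencies. For large dyadic $\mu$, Proposition \ref{pr:enss} with $v=C_1$ and $B=0$ gives
$$
\|P_\mu^\pm\psi(t)\|\le C\mu^{-1}+\|P_\mu^\pm\psi(0)\|+\|P_\mu^\pm\psi_+\| .
$$
Hence
\begin{equation}\label{tight}
\lim_{K\to\infty}\,\sup_{t\ge0}\|\hat\psi(t)\|_{L^2(|\xi|>K)}=0 .
\end{equation}
For bounded frequencies, weak convergence implies local strong convergence. So $\vec u(t_n,\cdot+y_n)$ converges in $X_{loc}$.\qed

\subsection{Proof of (2)}

\subsubsection{The nearby waves}
Since $|c_0|<\sqrt2$, the essential spectrum of $H$ is $[1-c_0^4/4,\infty)$, which does not contain zero. For $c$ near $c_0$, the implicit function theorem gives a locally unique, smooth solution $(w,\lambda)=(\vp_c,\lambda_c)$ of
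$$
w''''+c^2w''+w+N_V(w)=\lambda\vp',\qquad\dpr{w-\vp}{\vp'}=0 .
$$
Pairing with $w'$ shows that $\lambda_c=0$. Consequently, every traveling wave with data within $\de$ of $\vec\vp$ has a speed $c=c_0+O(\de)$, and its profile is a translate of $\vp_c$ by $O(\de)$. This applies to all the limits in (1).

We have $P(\vec\vp_c)=c\|\vp_c'\|^2$, and $H\p_c\vp_c=-2c_0\vp''$ at $c=c_0$. Also $\vec\vp_c$ is a critical point of $E-cP$. Therefore
\begin{equation}\label{dP}
\frac{d}{dc}E(\vec\vp_c)=c\frac{d}{dc}P(\vec\vp_c),\qquad
\frac{d}{dc}P(\vec\vp_c)\Big|_{c_0}=\|\vp'\|^2+4c_0^2\dpr{H^{-1}\vp''}{\vp''}.
\end{equation}
The last number is nonzero when $|c_0|\ne\omega^*(H)$, and negative when $|c_0|>\omega^*(H)$.

Let $c_-$ and $c_+$ be the infimum and the supremum of the speeds of all the limits in (1). We shall prove that $c_-=c_+$.

\subsubsection{Radiation with other velocities}
Let $t_n$ give a limit wave of speed $c$, and fix $\La>0$. We follow a point at which this wave has $|Ju^\infty|\ge\rho_1$, and use \eqref{core} at the times $t_n$ and $t_n+\La$. This gives $|y(t_n+\La)-y_n-c\La|\le2A$ for large $n$. By (1), for all large $t$,
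$$
c_-\La-2A\le y(t+\La)-y(t)\le c_+\La+2A .
$$
Together with \eqref{speed}, this shows that for every $\eta>0$ and all $t\ge s\ge0$,
\begin{equation}\label{speed2}
(c_--\eta)(t-s)-C_\eta\le y(t)-y(s)\le(c_++\eta)(t-s)+C_\eta .
\end{equation}
The function $\Om'$ is an increasing bijection of $\R$. Let $\Xi=[\xi_-,\xi_+]$ be the preimage of $[c_-,c_+]$. Since $c_0\ne0$, $\Om''$ is bounded below on $\Xi$. So $\xi_+-\xi_-\le C(c_+-c_-)$, with $C$ independent of small $\de$.

For $t_n$ as above, put $r_n=\psi(t_n)-\psi^\infty(0,\cdot-y_n)$. Then $\|r_n\|\le2\de$ and $r_n(\cdot+y_n)\rightharpoonup0$. We claim that
\begin{equation}\label{scat}
\|p(D)(r_n-S(t_n)\psi_+)\|\to0\qquad\text{for every }p\in C_c^\infty(\R\setminus\Xi).
\end{equation}
By symmetry, we may assume that $p$ is supported to the right of $\Xi$. By \eqref{speed2}, Proposition \ref{pr:enss} applies with $\mu=1$. Thus $p(D)S(t_n)\psi_+$ and $p(D)S(t_n)\psi(0)$ tend to zero in $L^2(x<y_n+B)$. Also $p(D)r_n\to0$ in $L^2(|x-y_n|\le B)$, by weak convergence. On the two remaining half-lines we use the estimate in the proposition. We find that the upper limit of the norm in \eqref{scat} is at most
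$$
C(1+B)^{-1}+\|p(D)\psi^\infty(0)\|_{L^2(|x|>B)} .
$$
Letting $B\to\infty$ proves \eqref{scat}.

\subsubsection{Convergence of the speed}
We use a combination of the conserved quantities which almost ignores the frequencies in $\Xi$. Let $\theta=\xi_-/\Om(\xi_-)$ and $q(\xi)=\xi/\Om(\xi)-\theta$. Then $|\theta|\le1/\sqrt2$, $\max_\Xi|q|\le C(c_+-c_-)$, and
$$
Q:=P-\theta E=\frac12\dpr{q(D)\psi}{\psi}-\theta\int V(Ju).
$$
By \eqref{core}, the last integral converges along $t_n$ to its value on the limit wave. By weak convergence and the conservation of $Q$,
$$
Q(\vec u(0))=Q(\vec\vp_c)+\frac12\lim_n\dpr{q(D)r_n}{r_n}.
$$
Outside any neighborhood of $\Xi$, \eqref{scat} and \eqref{tight} allow us to replace $|\hat r_n|$ by $|\hat\psi_+|$ in this limit. Inside it we use $\|r_n\|\le2\de$. Shrinking the neighborhood, we obtain
$$
\Big|Q(\vec\vp_c)-Q(\vec u(0))+\frac1{4\pi}\int_{\R\setminus\Xi}q\,|\hat\psi_+|^2d\xi\Big|\le2\de^2\max_\Xi|q|\le C\de^2(c_+-c_-).
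$$
This holds for the speed $c$ of every limit wave, and so for $c=c_\pm$ by continuity. Hence
$$|Q(\vec\vp_{c_+})-Q(\vec\vp_{c_-})|\le2C\de^2(c_+-c_-).$$
By \eqref{dP}, $\frac d{dc}Q(\vec\vp_c)=(1-\theta c)\frac d{dc}P(\vec\vp_c)$. Since $|\theta c|\le|c|/\sqrt2$, this is bounded away from zero near $c_0$, uniformly in $\de$. For small $\de$ we conclude that $c_-=c_+=:c_\infty$.

All the limits in (1) are now translates of $\vec\vp_{c_\infty}$ by at most one. Choose $\tilde y(t)\in[y(t)-1,y(t)+1]$ to minimize the distance from $\vec u(t,\cdot+\tilde y(t))$ to $\vec\vp_{c_\infty}$, in a metric for $X_{loc}$. Then \eqref{conv} follows from (1) and \eqref{speed2}.\qed

\subsection{Proof of Corollary \ref{cor:2}}
We use the following form of the theorem of Grillakis, Shatah and Strauss \cite{GSS}. Suppose that the Hessian of $E-c_0P$ at $\vec\vp$ has exactly one negative direction, that its kernel is spanned by $\p_x\vec\vp$, and that the rest of its spectrum is positive and bounded away from zero. If $d(c)=(E-cP)(\vec\vp_c)$ satisfies $d''(c_0)>0$, then the wave is orbitally stable.

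Here the Hessian is the form $\dpr{Hw_1}{w_1}+\|w_2+c_0w_1'\|^2$, which has the required properties. By \eqref{dP}, $d''(c_0)=-\frac d{dc}P(\vec\vp_c)|_{c_0}>0$. So data close to $\vec\vp$ give global solutions satisfying \eqref{orb}, and Theorem \ref{th:as} applies.\qed

\subsection{Proof of Proposition \ref{pr:enss}}
By \eqref{duh}, the first function in the estimate is $-i\int_0^t\Pi S(t-s)N_V(u(s))\,ds$. The second is a weak limit of $i\int_t^T\Pi S(t-s)N_V(u(s))\,ds$, along a sequence $T\to\infty$. The source $N_V(u(s))$ is bounded in $L^2$ and supported in $|x'-y(s)|\le A$.

Put $\si=|t-s|$. Up to a constant, the kernels that occur are $k(\si,Y)$ with $Y=x-x'$ in the first case, and $k(-\si,-Y)$ with $Y=x'-x$ in the second. In both cases, for $x$ in the relevant half-line,
$$
d:=v\si-Y\ge B-A-A_1,\qquad\si\Om'(\xi)-Y\ge\ka\mu\si+d .
$$
If $\mu\si+B$ exceeds a suitable constant, then $\ka\mu\si+d$ is comparable to $\mu\si+|d|+B$, and also to $\mu\si+|Y|$. Lemma \ref{le:lin}(a) then bounds the kernel by $C(|Y|+\mu\si+B)^{-3}$. Otherwise we use the $L^2$ boundedness of $\Pi S(t-s)$. In either case, the integrand has norm at most $C(1+\mu\si+B)^{-2}$ on the half-line. Integration in $\si$ gives the estimate.

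For compactly supported $f$, the last assertion follows from Lemma \ref{le:lin}(a) in the same way, since $y(t)\le vt+C$. The general case follows by density.\qed

\appendix
\section{Proof of Lemma \ref{le:uc}}

We reduce the lemma to a Carleman estimate for the Schr\"odinger operator. Such estimates are classical \cite{SaSc,Is}, and we include the short proof of the one we need.

Let $L=i\p_t+\p_x^2$ and $W=(w,\,-iw_t+w_{xx})$. Then $LW_1=\overline{W_2}$, $LW_2=w_{tt}+w_{xxxx}$ and $w_{xx}=\Re W_2$. So on compact sets,
\begin{equation}\label{ineq}
|LW|\le C(|W|+|W_x|).
\end{equation}
Let $\Theta=x^2/2-\La t^2$ and $s>0$. Then $e^{s\Theta}Le^{-s\Theta}=L_1+L_2$, where
$$
L_1=i\p_t+\p_x^2+s^2x^2,\qquad L_2=-2sx\p_x-s+2is\La t .
$$
The operator $L_1$ is symmetric and $L_2$ is skew-symmetric. For $v\in C_c^\infty(\R^2)$,
$$
\|(L_1+L_2)v\|^2\ge\dpr{[L_1,L_2]v}{v}=4s\|v_x\|^2+4s^3\|xv\|^2-2s\La\|v\|^2 .
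$$
Take $v=e^{s\Theta}f$, so that $e^{s\Theta}f_x=v_x-sxv$. For $f\in C_c^\infty(\{x>1\})$ and large $s$, we get
\begin{equation}\label{carl}
s\iint e^{2s\Theta}(|f|^2+|f_x|^2)\le\iint e^{2s\Theta}|Lf|^2 .
\end{equation}

By translations and the reflection $x\to-x$, it suffices to prove the following: if $W$ vanishes near $(0,x_1)$, with $x_1>3$, then $W(0,3)=0$. On a thin strip $|t|<\de$, we may replace $W$ by zero for $x\ge x_1$. It remains smooth and still satisfies \eqref{ineq}. Choose $\La$ so large that the compact set $\{0<x\le x_1,\ \Theta\ge1\}$ lies in this strip.

Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. We apply \eqref{carl} to the components of $\mathbf 1_{x>0}\,\zeta(\Theta)W$. With $U=\{0<x\le x_1,\ \Theta\ge2\}$, \eqref{ineq} gives
$$
(s-C)\iint_Ue^{2s\Theta}(|W|^2+|W_x|^2)\le Ce^{4s}.
$$
Letting $s\to\infty$, we find that $W=0$ on $U$. This set contains a neighborhood of $(0,3)$.\qed

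\end{document}
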